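\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rel}{rel}
\DeclareMathOperator{\diag}{diag}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[]{Porter's theorem and the Gauss--Kuzmin law for continued fractions in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We count the relative minima, and the faces of the Klein polyhedron, on average over the sublattices of $\Z^n$ of a given index $N$. For all $n$ and $N$ we obtain an expansion in powers of $\log N$ with a power-saving error, extending Porter's theorem. We deduce that the frequencies of facets of Klein polyhedra have finite total mass in every dimension. This answers a question of Kontsevich--Suhov and Karpenkov and gives a Gauss--Kuzmin law for generic lattices.
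\end{abstract}

\section{Introduction}

The statistics of ordinary continued fractions are well understood. For a generic real number the partial quotients obey the Gauss--Kuzmin law. For fractions with a fixed denominator, Heilbronn \cite{Hei} found the leading term of the mean length, and Porter \cite{Por} found the next term with a power-saving error. A lattice in $\R^n$ has two classical analogues of a continued fraction: the relative minima of Minkowski and Voronoi, and the Klein polyhedron. One would like to have the same statistics for them.

For sublattices of $\Z^n$ of index $N$, Illarionov \cite{I14} found the leading term of the mean number of relative minima in every dimension. Ustinov \cite{Ust} proved an analogue of Porter's theorem for Minkowski bases when $n=3$, using Kloosterman sums. Less is known about Klein polyhedra. For $n=3$, Illarionov obtained asymptotics for vertices and for faces of a fixed type \cite{I13}, and for the whole $f$-vector after a further average over $N$ \cite{I20}. For general $n$, one has the order of magnitude of the mean number of vertices \cite{IS}, and the leading term for facets of a fixed type with an interior lattice point \cite{I18}. To our knowledge, for $n\ge4$ no power saving was known, nor the leading term for the number of all faces of a given dimension.

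For generic lattices, Kontsevich and Suhov \cite{KS} answered a question of Arnold \cite{Arn} by showing that each type of facet has a frequency. They left open whether these frequencies have a finite sum, which is what one needs to get a probability distribution. The question is also Problem 17 in Karpenkov's list \cite{Kar}. Aggarwal and Andritsch \cite{AA} recently settled it for $n=3$.

In the present paper we solve both problems in every dimension.

\subsection{Notations}

We fix $n\ge2$ and put $m:=n-1$.
\begin{itemize}
\item $\cL_n(N)$ is the set of sublattices of $\Z^n$ of index $N$, and $\ell_n(N)$ is its cardinality. $\cM(N)$ is the set of $M\in\Mat_n(\Z)$ with $|\det M|=N$.
\item A matrix $M$ is a \emph{basis} of the lattice $M\Z^n$. Its rows are $r_1,\dots,r_n$, with Euclidean lengths $|r_i|$, and $\Delta(M):=|\det M|/\prod|r_i|\le1$. We write $\|\cdot\|$ for the largest absolute value of an entry of a matrix or of a coefficient of a polynomial.
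\item $A$ is the group of positive diagonal matrices $T=\diag(T_1,\dots,T_n)$. It acts on matrices from the left. For an $A$-invariant function $f$ put
\[
I(f):=\int_{S^n}f(M)\,|\det M|^{-n}\,dM,\qquad \kappa(f):=\frac{I(f)}{m!\,\zeta(2)\cdots\zeta(n)},
\]
where each row runs over the unit sphere $S\subset\R^n$ with its surface measure. Thus $I$ is the invariant integral on $A\backslash\GL_n(\R)$.
\item $C,\delta>0$ may change from line to line. They and all implied constants depend only on $n$ and on the constants in the hypotheses at hand. Implied constants may also depend on $\ep>0$.
\end{itemize}

A nonzero $v\in\Lambda$ is a \emph{relative minimum} if every nonzero $u\in\Lambda$ with $|u_i|\le|v_i|$ for all $i$ has $|u_i|=|v_i|$ for all $i$.

Let $\Lambda^+$ be the set of nonzero points of $\Lambda$ in $\R_{\ge0}^n$. Its convex hull $\cK(\Lambda)$ is the \emph{Klein polyhedron}. Let $T\in A$, and suppose that $\sum u_i/T_i\ge1$ on $\Lambda^+$ with equality at $n$ linearly independent points. The convex hull $\Phi_T$ of the points where equality holds is called a \emph{facet} of $\Lambda$. For $\Lambda\subset\Z^n$, and for almost every real lattice, these are exactly the compact facets of $\cK(\Lambda)$. The \emph{type} of a compact face $F$ is the $\GL_n(\Z)$-orbit of the lattice polytope $M^{-1}F$, where $M$ is a basis of $\Lambda$.

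\subsection{Counting}

We say that a function $\varphi$ on $\bigcup_N\cL_n(N)$ has a \emph{Porter expansion with constant $\kappa$} if, for some $\delta>0$ and all $N\ge1$,
\begin{equation}\label{porter}
\sum_{\Lambda\in\cL_n(N)}\varphi(\Lambda)=N^m\sum_{d\mid N}P_d(\log N)+O(N^{m-\delta}).
\end{equation}
Here the $P_d$ are polynomials of degree at most $m$, independent of $N$, such that $\|P_d\|\ll d^{-1}(\log2d)^C$ and the coefficient of $x^m$ in $P_d$ is $\kappa\,\ell_m(d)d^{-m}$. By \eqref{ell} below, the mean of $\varphi$ over $\cL_n(N)$ is then
\[
\kappa(\log N)^m+\sum_{j<m}c_j(N)(\log N)^j+O(N^{-\delta}),
\]
where the $c_j(N)$ are normalized divisor sums of size $O((\log\log3N)^C)$. For prime $N$ the mean is $P_1(\log N)+O(N^{-\delta})$.

\begin{thm}\label{minima}
For every $n\ge2$, the number of relative minima has a Porter expansion with a positive constant.
\end{thm}

\begin{thm}\label{faces}
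Let $n\ge2$ and let $\omega$ be a real function on types with $|\omega|\le1$. Let $\varphi_\omega(\Lambda)$ be the sum of $\omega$ over the compact faces of $\cK(\Lambda)$. Then $\varphi_\omega$ has a Porter expansion, uniformly in $\omega$. Its constant is $\sum_\tau\omega(\tau)\kappa_\tau$, where the numbers $\kappa_\tau\ge0$ do not depend on $\omega$ and have a finite sum. For each $0\le k\le m$, the constant for the number of compact $k$-dimensional faces is positive.
\end{thm}

We make no attempt to optimize $\delta$. For $n\le3$, Kloosterman sums are the better tool for that purpose.

\subsection{The Gauss--Kuzmin law}

Let $\tau$ be a type of facets, represented by a lattice polytope $\Phi$. Let $\vol(\tau)$ be the volume of the pyramid over $\Phi$ with apex $0$, and let $\gamma_\tau$ be the order of the stabilizer of $\Phi$ in $\GL_n(\Z)$. The \emph{relative frequency} of $\tau$ is
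\[
\rel(\tau):=I\big(\mathbf 1\{M:\ M\Phi\text{ is a facet of }M\Z^n\}\big).
\]
Up to normalization, this is the M\"obius measure of the set of simplicial cones whose Klein polyhedron has $\Phi$ as a facet, as in \cite{Kar,AA}.

\begin{thm}\label{GK}
Let $n\ge2$, and let $\tau$ run over types of facets.
\begin{enumerate}
\item We have $\kappa_\tau=\rel(\tau)/(m!\,\zeta(2)\cdots\zeta(n)\gamma_\tau)$ and $\sum_\tau\rel(\tau)<\infty$. Moreover $\sum_{\vol(\tau)\ge V}\rel(\tau)\ll V^{-1+\ep}$ for $V\ge1$.
\item There is $c>0$ such that the following holds for almost every unimodular lattice in $\R^n$. The number of its facets $\Phi_T$ with $\max_{i,j}T_i/T_j\le e^t$ is asymptotic to $ct^m$ as $t\to\infty$. For every bounded $\omega$, the average of $\omega$ over these facets tends to $\sum\omega(\tau)\kappa_\tau/\sum\kappa_\tau$.
\end{enumerate}
\end{thm}

Part (1) answers Problems 16 and 17 of \cite{Kar}. By Theorem \ref{faces}, the distribution in part (2) is also the limiting distribution of the facets of lattices of index $N$, as $N\to\infty$ through all integers.

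\subsection{Matrices of given determinant}

These theorems come from one counting statement. A real function $f$ on a Euclidean space has \emph{complexity at most $Y$} if $|f|\le Y$ and $f(x)$ depends only on the signs ($+$, $-$ or $0$) at $x$ of at most $Y$ polynomials of degree at most $Y$.

\begin{thm}\label{general}
Let $a,b>0$ and let $\varphi$ be a function on $\bigcup_N\cL_n(N)$. For every $Y\ge2$, let $f_Y$ be an $A$-invariant function on $\Mat_n(\R)$, of complexity at most $Y^a$, that vanishes unless $\Delta\ge Y^{-a}$. Suppose that, uniformly in $N$ and $Y$ and with $M$ running over the bases of $\Lambda\in\cL_n(N)$,
\begin{enumerate}
\item[(i)] $|\varphi(\Lambda)|+\sum_M|f_Y(M)|\ll(\log2N)^a$ for every $\Lambda$;
\item[(ii)] $\varphi(\Lambda)=\sum_Mf_Y(M)$ for all but $O(N^{m+\ep}Y^{-b})$ lattices $\Lambda$.
\end{enumerate}
Then $\varphi$ has a Porter expansion, and its constant satisfies $\kappa=\kappa(f_Y)+O(Y^{-b/2})$.
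\end{thm}

\subsection{Outline of the paper}

As in \cite{Hei,Ust}, we count matrices of determinant $N$ in an $A$-invariant region. The logarithms of the row lengths fill a simplex of size $\log N$. Its interior gives the leading term. The lower order terms come from its faces, where some rows stay bounded and equidistribution fails. Zhang \cite{Zha} obtains the second term of a divergent torus integral on $\SL_2$ from the sides of a corner in this manner, with separate arguments for generic and focusing ranges. Our treatment of the corner is also close to the hyperbola method of Blomer and Br\"udern \cite{BB}.

We first deduce Theorems \ref{minima}--\ref{GK} from Theorem \ref{general} (Sec.~\ref{s22} and \ref{s23}), and reduce the latter to a single truncated function (Sec.~\ref{s24}). The truncated count (Sec.~\ref{s25}) rests on two estimates. One is an expansion at the corner (Sec.~\ref{s26}). The other says that the longest row may be treated as a continuous variable, however short the other rows are (Sec.~\ref{s27}). App.~\ref{appA} bounds the number of degenerate lattices, and App.~\ref{appB} treats Hecke points with a sharp cut-off.

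\section{Continued fractions of integer lattices}

\subsection{Preliminaries}

Fix $k$ coordinates. Prescribe the intersection of $\Lambda\in\cL_n(N)$ with their span, of index $N/e$, and the projection of $\Lambda$ to the other coordinates, of index $e$. Then
\begin{equation}\label{glue}
\text{there are exactly }(N/e)^{n-k}\text{ such lattices }\Lambda.
\end{equation}
In particular,
\begin{equation}\label{ell}
N^m\le\ell_n(N)=\sum_{d\mid N}\ell_m(d)(N/d)^m\ll N^m\log2N.
\end{equation}
We often use a standard consequence of Minkowski's second theorem. If a box centred at $0$ contains a set of points of a lattice $\Lambda$ of full rank, then it contains $O(\text{volume}/\det\Lambda)$ points of $\Lambda$.

Complexity does not increase under affine substitutions. A function of complexity at most $Y$ has total variation $O(Y^3)$ on every line.

\begin{lem}\label{sumint}
Let $h$ be supported in a box in $\R^s$ with sides $L_1,\dots,L_s\ge1$, and have total variation at most $V$ on every line parallel to an axis. Then
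\[
\sum_{z\in\Z^s}h(z)=\int h+O_s\big(VL_1\cdots L_s/\min_iL_i\big).
\]
\end{lem}

\begin{proof}
In one variable the error is at most the variation. Replace the sums by integrals one at a time.
\end{proof}

Let $Q$ be a polynomial of degree at most $m$, and let $q\ge2$. Suppose that $|Q|\le B$ at $n$ points of size $O(\log q)$ with mutual distances at least $1$. Lagrange's formula gives $\|Q\|\ll B(\log q)^m$. We apply this at points $Ki\log q+O(\log q)$, $1\le i\le n$, where $K$ is a large constant, and call this \emph{interpolating at powers of $q$}.

The next lemma is proved in App.~\ref{appA}.

\begin{lem}\label{rare}
Let $T_1,\dots,T_n>0$.
\begin{enumerate}
\item The number of $\Lambda\in\cL_n(N)$ having a nonzero point in $\prod[-T_i,T_i]$ is $O\big(N^{n-2+\ep}\prod\max(1,T_i)\big)$.
\item The number of $\Lambda\in\cL_n(N)$ having no nonzero point in $\prod[0,T_i]$ is $O\big(N^{n+\ep}/\prod T_i\big)$.
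\end{enumerate}
\end{lem}

\subsection{From matrices to continued fractions}\label{s22}

In this subsection we prove Theorems \ref{minima} and \ref{faces} assuming Theorem \ref{general}.

\subsubsection{Encoding by matrices}

For a real lattice $\Lambda$ and $T\in A$, we consider two weights $h(\Lambda,T)$.
\begin{enumerate}
\item[(a)] $h(\Lambda,T)$ is the number of relative minima $v$ with $|v_i|=T_i$ for all $i$.
\item[(b)] $h(\Lambda,T)$ is the sum of $\omega$ over the faces owned by $\Phi_T$, and is $0$ if $T$ does not define a facet. Here $\Phi_T$ \emph{owns} its face $F$ if every linear form that is nonnegative on $\Phi_T$ and zero on $F$ has a lexicographically nonnegative vector of coefficients.
\end{enumerate}
Both weights are unchanged when $\Lambda$ and $T$ are multiplied by the same element of $A$. Put
\[
\cB_Y:=\{B:\|B\|,\|B^{-1}\|\le Y\},\qquad \nu_Y(B):=\#\{\gamma\in\GL_n(\Z):B\gamma\in\cB_Y\},
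\]
and define
\begin{equation}\label{fY}
f_Y(M):=\sum_{T:\ T^{-1}M\in\cB_Y}\frac{h(M\Z^n,T)}{\nu_Y(T^{-1}M)}.
\end{equation}
Call $T$ \emph{good} for $\Lambda$ if $T^{-1}\Lambda$ has a basis in $\cB_Y$. The sum of $f_Y$ over the bases of $\Lambda$ is the sum of $h(\Lambda,T)$ over good $T$. The sum of $|f_Y|$ is at most $\sum_T|h(\Lambda,T)|$. Clearly $f_Y$ is $A$-invariant, and $\Delta\gg Y^{-2n}$ on its support.

We check that $f_Y$ has complexity $Y^{O(1)}$. Let $\cZ$ be the set of integer vectors with entries at most $nY$ in absolute value. If $T^{-1}M\in\cB_Y$, every lattice point in $\prod[-T_i,T_i]$ is of the form $Mz$ with $z\in\cZ$. In case (a), this gives $T_i=|(Mz)_i|$ for some $z\in\cZ$. In case (b), it gives $(1/T_i)_i=(1,\dots,1)(MU)^{-1}$ for a matrix $U$ with columns in $\cZ$. So there are $Y^{O(1)}$ candidate formulas for $T$. The matrices $\gamma$ counted by $\nu_Y$ have $\|\gamma\|\le nY^2$.

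Hence the signs of $Y^{O(1)}$ polynomials of bounded degree in $M$ decide which candidates occur and which coincide. They also decide the value of $\nu_Y$, the weight (a), and the polytope $M^{-1}\Phi_T$. Finally, the linear forms in (b) are the $\eta M^{-1}$, with $\eta$ in a pointed cone determined by $M^{-1}\Phi_T$ and $M^{-1}F$. By Cramer's rule this cone is generated by integer vectors of size $Y^{O(1)}$. So ownership is decided by the signs of the entries of $\eta M^{-1}$ for such vectors $\eta$. The bound $|f_Y|\le Y^{O(1)}$ is clear, since a face is determined by at most $n$ points of $\cZ$.

\subsubsection{Relative minima}

Let $\varphi^*(\Lambda)$ count the relative minima with no zero coordinate, and use the weight (a). For $\Lambda\in\cL_n(N)$, such minima satisfy $1\le|v_i|\le N$. Two of them cannot have the same signs and lie in the same dyadic box $\prod[2^{j_i},2^{j_i+1})$ in absolute value, because their difference would be smaller in every coordinate. This gives (i).

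If $h(\Lambda,T)\ne0$, then $T^{-1}\Lambda$ has no nonzero point in the open unit cube and has covolume $V=N/\prod T_i\ge1$. A reduced basis $B$ of it has $\|B\|\ll V$ and $\|B^{-1}\|\ll V^m$. So $T$ is good unless $\prod T_i\ll NY^{-1/n}$. Apply Lemma \ref{rare}(1) to the $O((\log2N)^n)$ dyadic choices of $T$. This gives (ii) with $b=1/n$, so $\varphi^*$ has a Porter expansion.

A vector supported on exactly $k$ coordinates is a relative minimum of $\Lambda$ if and only if it is one of the corresponding section. Let $S_k(N)$ be the sum of $\varphi^*$ over $\cL_k(N)$, so that $S_1=2$. By \eqref{glue}, the total number of relative minima over $\cL_n(N)$ is
\[
S_n(N)+\sum_{k=1}^{m}\binom nk\sum_{d\mid N}\ell_{n-k}(d)(N/d)^{n-k}S_k(N/d).
\]
Insert the expansions of the $S_k$ for $k\ge2$, and use $\ell_{n-k}(d)d^{-m}\ll d^{-k}\log2d$. The result has the form \eqref{porter}, and only $S_n$ contributes in degree $m$.

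\subsubsection{Faces}

Let $\Lambda\in\cL_n(N)$. Since $N\Z^n\subset\Lambda$, the set $\cK(\Lambda)$ is a polyhedron with vertices in $[0,N]^n$. Every facet $\Phi_T$ has $1\le T_i\le N$.

Each compact face $F$ has exactly one owner. Indeed,
\[
\{w:\ w\cdot u\ge1\text{ on }\Lambda^+,\ \ w\cdot u=1\text{ on }F\}
\]
is a nonempty polyhedron contained in $\{w_i\ge1/N\}$. Its vertices are the vectors $(1/T_i)_i$ with $\Phi_T\supset F$. Its tangent cone at such a vertex is the cone of linear forms in (b). So $\Phi_T$ owns $F$ precisely when this vertex is the lexicographically least point of the polyhedron. It follows that $\varphi_\omega(\Lambda)=\sum_Th(\Lambda,T)$.

We bound the number of vertices as in \cite{HL}. Suppose that distinct $u,v\in\Lambda^+$ have the same zero coordinates and lie in the same dyadic box. Then $2v-u\in\Lambda^+$, so $v$ is not a vertex. Hence there are $O((\log2N)^n)$ vertices and $O((\log2N)^{n^2})$ compact faces. This gives (i).

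For a facet $\Phi_T$, the lattice $T^{-1}\Lambda$ has $n$ independent points in the unit cube. So it has a basis $B$ with $\|B\|\ll1$ and $\|B^{-1}\|\ll\prod T_i/N$. For large $Y$, therefore, $T$ is good unless $\prod T_i\gg YN$. On the other hand, $\Lambda$ has no nonzero point in $\prod[0,T_i/2n]$. Rounding these sides down to powers of $2$ and using Lemma \ref{rare}(2), we get
\begin{equation}\label{large}
\#\{\Lambda\in\cL_n(N):\ \Lambda\text{ has a facet with }\textstyle\prod T_i\ge VN\}\ll N^{m+\ep}/V.
\end{equation}
This gives (ii) with $b=1$, uniformly in $\omega$.

Thus $\varphi_\omega$ has a Porter expansion. Its constant is linear in $\omega$, is nonnegative when $\omega\ge0$, and equals $\kappa(f_Y)+O(Y^{-1/2})$ uniformly in $\omega$. Each $f_Y$ involves only finitely many types, namely those with vertices in $\cZ$. So the constant equals $\sum\omega(\tau)\kappa_\tau$, with $\kappa_\tau\ge0$ and $\sum\kappa_\tau<\infty$.

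\subsubsection{Positivity}

Fix a small $c>0$. Let $\mathcal U$ be the union of the $A$-orbits of the matrices with diagonal entries $1$ and all other entries in $[c,2c]$. Let $M\in\mathcal U$ be a basis of $\Lambda\subset\Z^n$. The linear form $(1,\dots,1)M^{-1}$ has positive coefficients and takes integer values on $\Lambda$, so it defines a facet. For small $c$, this facet is the simplex spanned by the columns of $M$.

A vertex $v$ of $\cK(\Lambda)$ is a relative minimum, since otherwise it is the midpoint of two points $v\pm u\in\Lambda^+$. If $v$ is a column of $M\in\mathcal U$, then all columns of $M$ lie in a box with sides $O(v_i)$. By minimality of $v$, this box has $O(1)$ lattice points. So each vertex, and hence each face, belongs to $O(1)$ of these simplices.

Consequently, the number of bases of $\Lambda$ in $\mathcal U$ is at most a constant times the number of relative minima. It is also at most a constant times the number of $k$-faces, for each $k$. By Theorem \ref{general} with $f_Y=\mathbf 1_{\mathcal U}$, it has a Porter expansion with constant $\kappa(\mathbf 1_{\mathcal U})>0$. Comparing along prime $N$ completes the proof of Theorems \ref{minima} and \ref{faces}.

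\subsection{Proof of Theorem \ref{GK}}\label{s23}

Let $\omega$ be the indicator function of a type $\tau$ of facets. A facet always owns itself. Unfolding the sum over the polytopes of type $\tau$ in \eqref{fY}, we find that $\gamma_\tau I(f_Y)$ is the integral defining $\rel(\tau)$, restricted to those $M$ for which the facet $M\Phi$ has a good $T$. Letting $Y\to\infty$ gives the formula for $\kappa_\tau$. Finite subgroups of $\GL_n(\Z)$ have bounded order, so $\sum\rel(\tau)\ll\sum\kappa_\tau<\infty$.

Next let $\omega$ be the indicator function of the types of facets with $\vol(\tau)\ge V$. Such a facet has $\prod T_i\ge VN$. By \eqref{large}, (i) and \eqref{porter}, we have $P_1(\log p)\ll p^\ep/V+p^{-\delta}$ for primes $p$. Interpolate at primes within a factor $2$ of powers of $2V$. This gives $\|P_1\|\ll V^{-1+\ep}$ and proves (1).

For (2), let $A^1:=A\cap\SL_n(\R)$. Fix a compactly supported continuous function $\rho\ge0$ on $A^1$ of integral $1$. For a unimodular lattice $\Lambda$ put
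\[
\Psi_\tau(\Lambda):=\sum_{\Phi_T\text{ of type }\tau}\rho\big(T/(\det T)^{1/n}\big).
\]
By unfolding, $\int\Psi_\tau$ is a fixed positive multiple of $\rel(\tau)/\gamma_\tau$. By (1), the function $\sum_\tau\Psi_\tau$ is integrable.

The group $A^1$ acts ergodically on the space of unimodular lattices, by Moore's theorem. In logarithmic coordinates, the sets $\Omega_t:=\{T\in A^1:\max T_i/T_j\le e^t\}$ are dilates of a convex body. Apply the pointwise ergodic theorem along $\Omega_t$ to each $\Psi_\tau$ and to their sum. The integral $\int_{\Omega_t}\Psi_\tau(T^{-1}\Lambda)\,dT$ lies between the numbers of facets of type $\tau$ with parameters $t-O(1)$ and $t+O(1)$.

So for almost every $\Lambda$, the number of facets of each type is $(c'\kappa_\tau+o(1))t^m$, and the number of all facets is $(c'\sum\kappa_\tau+o(1))t^m$, where $c'>0$ depends only on $n$. The proportions of the types thus converge pointwise to a probability vector. Hence they converge in $\ell^1$, which proves (2).

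\subsection{Removing the truncation}\label{s24}

\begin{prop}\label{trunc}
Let $Y\ge2$. Let $f$ be $A$-invariant, of complexity at most $Y$, and zero unless $\Delta\ge1/Y$. Suppose that the sum of $|f|$ over the bases of any $\Lambda\in\cL_n(N)$ is $O((\log2N)^a)$, for all $N$. Then
\[
\sum_{M\in\cM(N)}f(M)=N^m\sum_{d\mid N}P_d(\log N)+O(Y^CN^{m-\delta}).
\]
Here $\deg P_d\le m$, $\|P_d\|\ll d^{-1}(\log2dY)^C$, and the coefficient of $x^m$ in $P_d$ is $\kappa(f)\ell_m(d)d^{-m}$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{general} assuming Proposition \ref{trunc}]
Let $P_{Y,d}$ be the polynomials attached to $f_Y$, and put $Q_{Y,N}:=\sum_{d\mid N}P_{Y,d}$. By (i) and (ii),
\begin{equation}\label{approx}
N^{-m}\sum_{\Lambda\in\cL_n(N)}\varphi(\Lambda)=Q_{Y,N}(\log N)+O(N^\ep Y^{-b}+Y^CN^{-\delta}).
\end{equation}
For a prime $p>N$ we have $\|Q_{Y,Np}-Q_{Y,N}\|\ll(NpY)^\ep/p$. Let $Y\le Y'\le2Y$, and apply \eqref{approx} with $Np$ in place of $N$, for both $Y$ and $Y'$. This gives
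\[
(Q_{Y',N}-Q_{Y,N})(\log Np)\ll(Np)^\ep\big(Y^{-b}+Y^Cp^{-\delta}\big).
\]
Interpolating at primes near powers of $2NY$, we get $\|Q_{Y',N}-Q_{Y,N}\|\ll(NY)^\ep Y^{-b}$. Hence $Q_{Y,N}$ converges as $Y\to\infty$. By M\"obius inversion, $P_{Y,d}$ converges to a polynomial $P_d$, and
\[
\|P_d-P_{Y,d}\|\ll d^\ep Y^{-b/2}.
\]
The choice $Y=2d^{4/b}$ gives $\|P_d\|\ll d^{-1}(\log2d)^C$. The case $d=1$ gives $\kappa(f_Y)=\kappa+O(Y^{-b/2})$ for some $\kappa$, and this determines all the coefficients of $x^m$. Taking for $Y$ a small power of $N$ in \eqref{approx} gives \eqref{porter}.
\end{proof}

\subsection{The truncated count}\label{s25}

Write $M=(r_1;R)$, where $R$ has rows $r_2,\dots,r_n$. For $\beta\in\R^m$ let $u_\beta$ be the unipotent matrix with $u_\beta M=(r_1+\beta R;R)$.

\begin{prop}\label{shear}
Let $Y\ge2$ and $Z_1,\dots,Z_n\ge1$, with $Z_1=\max Z_i$ and $\prod Z_i\le YN$. Let $F$ have complexity at most $Y$ and vanish unless $|r_i|\le Z_i$ for all $i$. Then for all $\beta\in[0,1]^m$,
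\[
\sum_{M\in\cM(N)}F(M)=\sum_{M\in\cM(N)}F(u_\beta M)+O(Y^CN^{m-\delta}).
\]
\end{prop}

Let $f$ be as in Proposition \ref{trunc}. For $R$ of rank $m$ and real $X\ge1$, put
\[
J(R,X):=\prod_{j\ge2}|r_j|^{-n}\int_S\frac{f(\theta;R)}{\Delta(\theta;R)^n}\,
\mathbf 1\Big\{\Delta(\theta;R)\,|r_2|\cdots|r_n|\max_{j\ge2}|r_j|\le X\Big\}\,d\theta.
\]
For $L\in\cL_m(D)$, let $G_L(X)$ be the sum of $J(R,X)$ over all $R$ of rank $m$ with columns in $L$.

\begin{prop}\label{corner}
There is a polynomial $P_L$ of degree at most $m$, whose coefficient of $x^m$ is $D^{-n}I(f)/n!$, such that for all $X\ge1$,
\[
G_L(X)=P_L(\log X)+O\big((DY)^CX^{-1/(2n)}\big).
\]
\end{prop}

\begin{proof}[Proof of Proposition \ref{trunc} assuming Propositions \ref{shear} and \ref{corner}]
Split $\cM(N)$ according to the first row of maximal length. After permuting rows, it suffices to treat the function $F$ obtained by restricting $f$ to $|r_1|\ge|r_j|$ for all $j$, with some of these inequalities strict. We prove the statement for $F$ with $\kappa(f)/n$ in place of $\kappa(f)$.

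\smallskip
\emph{Step 1: the first row becomes continuous.}
Cut $F$ into pieces according to $Z_i/2<|r_i|\le Z_i$, where the $Z_i\ge1$ are powers of $2$. Only $O((\log YN)^n)$ pieces meet $|\det M|=N$, and they have $\prod Z_i\le2^nYN$. Apply Proposition \ref{shear} to each piece and average over $\beta\in[0,1]^m$.

Fix $R$ of rank $m$ and let $d:=[\Z^m:R\Z^n]$, the greatest common divisor of its maximal minors. The equation $\det(r;R)=\pm N$ has a solution $r\in\Z^n$ exactly when $d\mid N$. For each sign the solutions then form $d$ cosets of $\Z^mR$. So the average over $\beta$ of the sum over $r$ is $d$ times the integral of $F(r;R)$ over the two hyperplanes $\det(r;R)=\pm N$, for the measure $dr/d(\det)$. In polar coordinates this integral is $N^mJ(R,N)$, and the strictness of the inequalities does not matter. Put
\[
H_d(X):=d\sum_{R:\ [\Z^m:R\Z^n]=d}J(R,X).
\]
We have shown that
\begin{equation}\label{step1}
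\sum_{M\in\cM(N)}F(M)=N^m\sum_{d\mid N}H_d(N)+O(Y^CN^{m-\delta}),
\end{equation}
and that for $d\mid N$,
\begin{equation}\label{Hd}
N^mH_d(N)=\int_{[0,1]^m}\ \sum_{M\in\cM(N),\ [\Z^m:R\Z^n]=d}F(u_\beta M)\,d\beta.
\end{equation}

\emph{Step 2: expansion of $H_d$.}
The number of $R$ of rank $m$ with columns in $L$ and $|r_j|\le Z_j$ is $O((\prod Z_j/D)^n)$. Summing dyadically gives $G_L(X)\ll Y^CD^{-n}(\log2XY)^m$. Interpolating at powers of $DY$ in Proposition \ref{corner} then gives $\|P_L\|\ll Y^CD^{-n}(\log DY)^C$.

Let $\mu$ be the M\"obius function of finite abelian groups. It is multiplicative, takes the value $(-1)^kp^{k(k-1)/2}$ on $(\Z/p)^k$, and vanishes on all other $p$-groups. For $L'$ of rank $m$ it satisfies
\[
\sum_{[L':L]=h}|\mu(L'/L)|\ll h^{m-1+\ep},\qquad
\sum_{L\subset L'}\frac{\mu(L'/L)}{[L':L]^n}=\frac1{\zeta(2)\cdots\zeta(n)}.
\]
By M\"obius inversion,
\[
H_d(X)=d\sum_{L'\in\cL_m(d)}\sum_{L\subset L'}\mu(L'/L)\,G_L(X).
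\]
Define $P_d$ by the same formula with $P_L$ in place of $G_L$. The series converges absolutely, and its coefficient of $x^m$ is $\kappa(f)\ell_m(d)d^{-m}/n$. In either series, the terms with $[L':L]>X^\eta$ contribute $O((dY)^CX^{-\eta+\ep})$. Choose $\eta$ small and apply Proposition \ref{corner} to the other terms. This gives
\begin{equation}\label{step2}
H_d(X)=P_d(\log X)+O\big((dY)^CX^{-\delta}\big).
\end{equation}

\emph{Step 3: the size of $P_d$.}
The matrices that contribute to \eqref{Hd} have entries $O(YN)$. By Lemma \ref{sumint}, we may replace the integral there by the average over $\beta\in q^{-1}\Z^m\cap[0,1)^m$, with a total error $O(1)$, for an integer $q\le(YN)^C$.

For such $\beta$, the integer matrix $\diag(q,1,\dots,1)u_\beta$ sends the bases of $\Lambda\in\cL_n(N)$ to the bases of a lattice in $\cL_n(qN)$. Since $f$ is $A$-invariant, each $\Lambda$ contributes $O((\log YN)^a)$. By \eqref{glue}, the number of $\Lambda$ involved is $\ell_m(d)(N/d)^m$. Hence
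\begin{equation}\label{step3}
H_d(N)\ll d^{-1}(\log YN)^{a+1}\qquad\text{for }d\mid N.
\end{equation}
Combine this with \eqref{step2} and interpolate at multiples of $d$ near powers of $dY$. We obtain $\|P_d\|\ll d^{-1}(\log2dY)^C$.

Finally, in \eqref{step1} use \eqref{step2} when $d$ is at most a small power of $N$. For larger $d$, use \eqref{step3} and the bound on $P_d$.
\end{proof}

\subsection{Expansion at the corner}\label{s26}

We prove Proposition \ref{corner}. Put $x:=\log X$. Whether the columns of $R$ lie in $L$ depends only on $R$ modulo $D$, and $D^{nm-n}$ classes occur. Fix one of them. The rows $r_2,\dots,r_n$ now run independently over residue classes modulo $D$.

Let $\nu_j$ be the counting measure on the class of $r_j$, and let $\nu$ be $D^{-n}$ times Lebesgue measure. Multiply both by $|r|^{-n}$ and restrict them to $|r|\ge1$. In polar coordinates $r=e^t\theta$ we have $\nu=D^{-n}\,dt\,d\theta$ with $t\ge0$.

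Write $\nu_j=\nu+\sigma_j$ and expand the product of the $\nu_j$. Consider the term with $\sigma_i$ for $i\in E\subset\{2,\dots,n\}$ and with $\nu$ for the other $p:=m-|E|$ rows. Let $\Theta$ be the matrix with rows $\theta_1,\dots,\theta_n$, where $\theta_1$ is the variable of integration in $J(R,X)$. Put
\[
s:=\max_{i\in E}t_i,\qquad y:=x-\log|\det\Theta|-\sum_{i\in E}t_i,
\]
with $s:=0$ if $E$ is empty. After integrating over the $t_j$ with $j\notin E$, the term becomes
\begin{equation}\label{term}
D^{-np}\int\frac{f(\Theta)}{|\det\Theta|^n}\,V_p(y,s)\prod_{j\notin E}d\theta_j\prod_{i\in E}d\sigma_i(r_i),
\end{equation}
where
\[
V_p(y,s):=\vol\{t\in[0,\infty)^p:\ t_1+\dots+t_p+\max(t_1,\dots,t_p,s)\le y\}.
\]

If $y\ge(p+1)s$, then
\begin{equation}\label{Vp}
V_p(y,s)=y^p/(p+1)!.
\end{equation}
To see this, put $t_0:=y-t_1-\dots-t_p$. The region is the part of a simplex where $t_0$ is the largest of $p+1$ coordinates, because $t_0\ge y/(p+1)\ge s$ is then automatic. Since $y\ge x-|E|s$, formula \eqref{Vp} holds whenever $s\le x/n$. In particular, the term with $E=\emptyset$ is a polynomial in $x$ whose coefficient of $x^m$ is $D^{-nm}I(f)/n!$.

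Now let $E\neq\emptyset$. We claim that, for every integer $k\ge0$, the part of \eqref{term} with $k\le s<k+1$ is
\begin{equation}\label{piece}
O\big(Y^C(1+x+k)^Ce^{-k}\big),
\end{equation}
and that the same is true with $y^p/(p+1)!$ in place of $V_p$.

The range $k\le s<k+1$ is a disjoint union of $|E|$ product sets. In each of them one row $r_i$ runs over the shell $e^k\le|r_i|<e^{k+1}$, and the other rows in $E$ stay in $|r|<e^{k+1}$. There each $\sigma_j$ has total variation $O(k+1)$. In the case of $V_p$, we also undo the integration over the $t_j$, which range over a set of volume $O((x+\log Y)^p)$.

Fix all variables except $r_i$. The quantity $\xi(r_i):=|r_i|\det\Theta$ is a linear form in $r_i$, and $e^k/Y\le|\xi|\le e^{k+1}$ on the support of $f$. Including the factor $|r_i|^{-n}$ from $\sigma_i$, the integrand is $f\cdot|\xi|^{-n}$ times one more factor. This factor is either the indicator function of a set defined by $O(1)$ inequalities of bounded degree, or $y^p/(p+1)!$, where $y$ is a constant minus $\log|\xi|$. In both cases the integrand has variation $O(Y^C(1+x+k)^pe^{-kn})$ on every line. By Lemma \ref{sumint}, its sum over the residue class differs from $D^{-n}$ times its integral by $O(Y^C(1+x+k)^pe^{-k})$. This proves \eqref{piece}.

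Replace $V_p$ by $y^p/(p+1)!$ in each of these parts and sum over $k$. By \eqref{piece} the series converges for every $x\ge0$, so its sum is a polynomial in $x$ of degree at most $p<m$. By \eqref{Vp}, only the parts with $k+1>x/n$ have been changed. Hence this polynomial differs from \eqref{term} by $O(Y^C(1+x)^Ce^{-x/n})$. Summing over $E$ and over the residue classes proves Proposition \ref{corner}.

\subsection{Almost invariance under shears}\label{s27}

We prove Proposition \ref{shear}. The rows of comparable largest size will be handled by the following lemma, proved in App.~\ref{appB}. Haar measure on $\SL_k(\R)$ is normalized so that $\SL_k(\Z)$ has covolume $1$.

\begin{lem}\label{hecke}
There is $\delta_0>0$ with the following property. Let $1\le k\le n$, and let $F$ be a function on $\Mat_k(\R)$ of complexity at most $Y$ that vanishes for $\|P\|>YN^{1/k}$. Then
\[
\sum_{P\in\Mat_k(\Z),\ \det P=N}F(P)=\ell_k(N)\Big(\int_{\SL_k(\R)}F(N^{1/k}h)\,dh+O(Y^CN^{-\delta_0})\Big).
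\]
\end{lem}

Let $F'$ be either $F$ or $M\mapsto F(u_\beta M)$. It has complexity at most $Y$ and vanishes unless $|r_i|\le nZ_i$ for all $i$. We evaluate the sum of $F'$ and show that the main term is the same in both cases.

We first record a crude bound. For fixed $c$, a lattice in $\cL_n(N)$ has $O(Y^n)$ bases with $|r_i|\le cZ_i$. Indeed, if there is one, then the box $\prod[-cZ_i,cZ_i]$ contains $O(Y)$ lattice points. In particular,
\begin{equation}\label{crude}
\#\{M\in\cM(N):|r_i|\le cZ_i\text{ for all }i\}\ll Y^nN^{m+\ep}.
\end{equation}

\subsubsection{Splitting the rows}

We may assume $Z_1\ge\dots\ge Z_n$. Let $0<\eta<1/n$ be small. Let $k$ be the least index with $Z_{k+1}<Z_kN^{-\eta}$, or $k:=n$ if there is none. Write $M=(U;W)$, where $U$ consists of the first $k$ rows. Let $g$ be the greatest common divisor of the maximal minors of $W$, and let $K:=\{z\in\Z^n:Wz=0\}$. If $k=n$, then $g=1$ and $K=\Z^n$.

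Call $W$ \emph{bad} if $g>N^\eta$, or if $K$ contains a nonzero $z$ with $|z|\le N^{1/k-\eta}/Z_1$. In the first case, $\Lambda=M\Z^n$ projects to the last $n-k$ coordinates with index $g$. By \eqref{glue}, there are $O(N^{m+\ep}g^{-k})$ such lattices for each $g\mid N$. In the second case, $Mz$ is a nonzero point of $\Lambda$ of length $O(N^{1/k-\eta})$ supported on the first $k$ coordinates. By Lemma \ref{rare}(1), there are $O(N^{m-k\eta+\ep})$ such lattices. So bad $W$ contribute $O(Y^CN^{m-\eta+\ep})$.

Fix $W$ of rank $n-k$ that is not bad, with $g\mid N$ and $|r_j|\le Z_j$ for $j>k$. Let the columns of the $n\times k$ matrix $H$ form a reduced basis of $K$, and put $H^+:=(H^{\mathsf T}H)^{-1}H^{\mathsf T}$. Every real $U$ is uniquely of the form
\[
U=PH^++BW,\qquad P=UH\in\Mat_k(\R),\quad B\in\Mat_{k\times(n-k)}(\R),
\]
and $|\det M|=g|\det P|$. Since $K$ is primitive, $U\mapsto UH$ maps the integer matrices onto $\Mat_k(\Z)$. For a given integral $P$, the $B$ for which $U$ is integral form $g^k$ cosets of $\Mat_{k\times(n-k)}(\Z)$. We index the columns of $B$ by $j=k+1,\dots,n$.

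On the part of the support of $F'$ where $|\det M|=N$, we have
\begin{equation}\label{support}
|B_{ij}|\ll YZ_i/Z_j,\qquad \|P\|\ll YN^{3n^2\eta}(N/g)^{1/k}.
\end{equation}
For the first bound, the matrix $\diag(Z_i)^{-1}M$ has bounded entries and determinant at least $1/Y$ in absolute value. So its inverse has entries $O(Y)$, and $|b_j|Z_j\ll Y|bW|$ for every row vector $b$. The rows of $PH^+$ are orthogonal to those of $W$, so the $i$-th row of $BW$ has length $O(Z_i)$.

For the second bound, which does not use $|\det M|=N$, note that
\[
\det K\le\prod_{j>k}Z_j\le YN^{1+n^2\eta}Z_1^{-k}.
\]
Every column of $H$ is longer than $N^{1/k-\eta}/Z_1$, and the product of their lengths is $O(\det K)$. Hence each has length $O(YN^{1/k+2n^2\eta}/Z_1)$. Now use $P=UH$ and $g\le N^\eta$.

\subsubsection{The sum over $B$}

Put $V:=\prod_{i\le k<j}Z_i/Z_j$. Each factor is at least $N^\eta$. By Lemma \ref{sumint} and \eqref{support}, replacing the sum over one coset of $B$ by the integral over $B$ costs $O(Y^CN^{-\eta}V)$.

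There is no error unless $F'$ is nonzero at some real $B^*$ for the given $W$ and $P$. In that case the coset has at least $V$ elements with $|B_{ij}-B^*_{ij}|\le Z_i/Z_j$. They give matrices in $\cM(N)$ with $|r_i|\ll Z_i$. By \eqref{crude}, the total error over all $W$, $P$ and cosets is $O(Y^CN^{m-\eta+\ep})$. When $k=n$, this step is not needed.

\subsubsection{The sum over $P$}

For each real $B$, apply Lemma \ref{hecke} to the sums over $\det P=\pm N/g$. By \eqref{support} we may take $O(YN^{3n^2\eta})$ as the parameter $Y$ there. After integration over $B$, the main term for the given $W$ is
\begin{equation}\label{main}
g^k\ell_k(N/g)\int\!\!\int_{|\det h|=1}F'\big((N/g)^{1/k}hH^++BW;\,W\big)\,dh\,dB.
\end{equation}
The matrices $B$ that matter fill a set of volume $O(Y^CV)$. There are $O(\prod_{j>k}Z_j^n)$ choices of $W$. Moreover
\[
V\prod_{j>k}Z_j^n=\Big(\prod_iZ_i\Big)^{n-k}\le(YN)^{n-k},\qquad g^k\ell_k(N/g)\ll N^{k-1+\eta+\ep}.
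\]
So the total error in this step is $O(Y^CN^{m+C\eta-\delta_0/2})$, with $C$ independent of $\eta$. This is a power saving once $\eta$ is small enough.

Let $u'\in\SL_k(\R)$ be the upper left block of $u_\beta$. The shear $u_\beta$ fixes $W$ and acts by $h\mapsto u'h$ and $B\mapsto u'B+B_0$, with $B_0$ constant. These maps preserve $dh$ and $dB$. Hence \eqref{main} is the same for both choices of $F'$, and Proposition \ref{shear} is proved.

\appendix

\section{Short vectors and empty boxes}\label{appA}

We prove Lemma \ref{rare}.

(1) Let $v\ne0$ and let $e$ be the greatest common divisor of its coordinates. To count the lattices containing $v$, we may apply an element of $\GL_n(\Z)$ and assume $v=(e,0,\dots,0)$. Then $v\in\Lambda$ means that $\Lambda$ meets the first axis in $d\Z$ for some $d\mid(e,N)$. By \eqref{glue}, each $d$ accounts for $\ell_m(N/d)d^m\ll N^{n-2+\ep}d$ lattices. The box contains $O(d^{-1}\prod\max(1,T_i))$ nonzero points of $d\Z^n$. Summing over $d\mid N$ gives the bound.

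(2) We use induction on $n\ge1$ and Khinchin's flatness theorem (see \cite{KL}). It states that a convex body with no point of $\Lambda$ in its interior has width $O_n(1)$ with respect to some nonzero vector of the dual lattice. So there is a nonzero dual vector $\zeta$ with $|\zeta_i|\ll1/T_i$ for all $i$.

Let $E$ be the support of $\zeta$ and $k:=|E|$. Let $\Lambda'$ be the projection of $\Lambda$ to the coordinates in $E$, of index $e\mid N$. Then $\zeta$ lies in the dual of $\Lambda'$, and has some order $h\mid e$ modulo $\Z^E$. Since its coordinates in $E$ are all nonzero, there are $O(h^k/\prod_{i\in E}T_i)$ choices of $\zeta$ for each $h$. Each choice leaves $\ell_k(e/h)$ possibilities for $\Lambda'$. So there are $O(e^{k+\ep}/\prod_{i\in E}T_i)$ possible $\Lambda'$.

If $k=n$, then $e=N$ and we are done. Otherwise, the section of $\Lambda$ along the other coordinates has index $N/e$ and has no nonzero point in the corresponding box. By induction there are $O((N/e)^{n-k+\ep}/\prod_{i\notin E}T_i)$ possible sections. By \eqref{glue}, the projection and the section leave $(N/e)^k$ choices of $\Lambda$. The product of the three counts is $O(N^{n+\ep}/\prod T_i)$. Summing over $E$ and $e$ completes the proof.

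\section{Hecke points with a sharp cut-off}\label{appB}

We prove Lemma \ref{hecke}. It is trivial for $k=1$, so let $k\ge2$, $G:=\SL_k(\R)$ and $\Gamma:=\SL_k(\Z)$. Let $\mathsf T_N$ be the operator on $L^2(G/\Gamma)$ that averages a function over the rescaled sublattices of index $N$. We use two known results.

First, $\mathsf T_N$ has norm $O(N^{-\delta_1})$ on the functions of mean zero, for some $\delta_1>0$. Indeed, by Clozel, Oh and Ullmo \cite{COU}, the normalized operator with elementary divisors $a_1\mid\dots\mid a_k$ has norm $O((a_k/a_1)^{-c})$ on this space, with $c>0$. The operator $\mathsf T_N$ is a convex combination of these. Those with $a_1>N^{1/(2k)}$ have total weight bounded by a negative power of $N$, because $\ell_k(N/a_1^k)\ll N^\ep a_1^{-k(k-1)}\ell_k(N)$. The others have $a_k/a_1\ge N^{1/(2k)}$.

Second, we use Wongkew's bound \cite{Won}. Let an algebraic subset of $\R^s$ have codimension at least $2$ and be defined by polynomials of degree $O(Y)$. Then for $0<\rho\le1$, its $\rho$-neighbourhood meets a ball of radius $O(Y)$ in a set of volume $O_s(Y^{2s}\rho^2)$.

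Put $F_0(h):=F(N^{1/k}h)$ for $h\in G$. Let $O_\rho$ be a connected symmetric neighbourhood of the identity in $G$ of radius comparable to $\rho$. Let $F^+(h)$ and $F^-(h)$ be the supremum and the infimum of $F_0$ on $O_\rho h$.

If $F^+(h)\ne F^-(h)$, then $\|h\|\ll Y$, and one of the polynomials defining $F_0$ vanishes somewhere on $O_\rho h$ without vanishing identically on $G$. Its zero set in $G$ has codimension at least $2$ in $\Mat_k(\R)$. The points $th$ with $1\le t\le1+\rho$ lie within $O(Y\rho)$ of that set, and Lebesgue measure is a constant times $t^{k^2-1}\,dt\,dh$. Wongkew's bound therefore gives
\[
\int_G(F^+-F^-)\ll Y^C\rho.
\]
This is trivially true if $\rho\gg1/Y$.

Let $\Psi$ and $\Psi^\pm$ be the sums of $F_0$ and $F^\pm$ over right translates by $\Gamma$. They are bounded by $O(Y^C)$, since two points of the support in the same $\Gamma$-coset differ by a matrix of norm $O(Y^k)$. The sum in the lemma equals $\ell_k(N)\,\mathsf T_N\Psi(\Z^k)$. Since $\mathsf T_N$ commutes with $G$,
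\[
\mathsf T_N\Psi^-(h\Z^k)\le\mathsf T_N\Psi(\Z^k)\le\mathsf T_N\Psi^+(h\Z^k)\qquad\text{for }h\in O_\rho.
\]
Average over $h\in O_\rho$, and use the Cauchy--Schwarz inequality and the norm bound. This gives
\[
\mathsf T_N\Psi(\Z^k)=\int_GF_0+O\big(Y^C(\rho+\rho^{-k^2}N^{-\delta_1})\big).
\]
Taking for $\rho$ a small negative power of $N$ completes the proof.

\end{document}
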